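\documentclass[12pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,hcentering,vcentering]{geometry}
\usepackage{hyperref}
\DeclareMathOperator{\cat}{CAT}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rad}{rad}
\newcommand{\bd}{\partial_\infty}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Random walks on CAT(0) spaces without rank one isometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

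Consider a countable group $G$ acting by isometries on a complete $\cat(0)$ space $X$, and a probability measure $\mu$ on $G$. We always take $\mu$ \emph{admissible}: its support generates $G$ as a semigroup. Multiplying independent elements of law $\mu$ gives the random walk $Z_n=\omega_1\cdots\omega_n$. The basic question about the path $(Z_nx)_n$ of a point $x\in X$ is whether it converges to a point of the visual boundary $\bd X$.

The answer is well understood in the presence of negative curvature. Convergence is due to Kaimanovich \cite{Kai00} and to Maher and Tiozzo \cite{MT18} for hyperbolic spaces, and to Ballmann \cite{Bal89} for compact rank one manifolds. Le Bars \cite{LB22} proved it for every non-elementary action on a proper $\cat(0)$ space such that $G$ contains a rank one isometry, with no moment condition on $\mu$. He later treated non-proper spaces with contracting isometries \cite{LB23}, a setting in which Choi \cite{Cho22} obtained limit laws. For finite-dimensional cube complexes, see Fern\'os, L\'ecureux and Math\'eus \cite{FLM18}.

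In this paper we remove the rank one assumption. The space $X$ will be proper, or of finite telescopic dimension in the sense of Caprace and Lytchak \cite{CL10}. The second class contains all finite-dimensional $\cat(0)$ spaces, locally compact or not. A \emph{flat} is a closed convex subset isometric to $\RR^k$ for some $k\geq0$. We call the action \emph{non-elementary} if $G$ fixes no point of $\bd X$ and preserves no flat.

Our first result concerns measures with finite first moment, that is, with $\sum_g\mu(g)d(x,gx)<\infty$. For such measures the \emph{drift} $\lambda=\lim\frac1nd(x,Z_nx)$ exists almost surely and is constant.

\begin{thm}\label{thm drift}
Let $X$ be a complete $\cat(0)$ space which is proper or of finite telescopic dimension, and let $G$ be a countable group acting on $X$ by isometries with no fixed point in $\bd X$. Let $\mu$ be an admissible probability measure on $G$ with finite first moment. The following are equivalent:
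\begin{enumerate}
\item[(i)] $G$ preserves no flat;
\item[(ii)] the drift $\lambda$ is positive;
\item[(iii)] almost surely, $(Z_nx)_n$ converges to a point of $\bd X$.
\end{enumerate}
\end{thm}

That (ii) implies (iii) is a theorem of Karlsson and Margulis \cite{KM99}, and the point is that (i) implies (ii). When the growth of $X$ is at most exponential, this can be deduced from non-amenability as in \cite{Gui80}, but we make no such assumption. The closest earlier result is due to Izeki \cite[Theorem A]{Ize23}, who proved the implication when $\mu$ is \emph{symmetric} and has finite \emph{second} moment. His theorem is a key tool in the recent work \cite{HIJKW26} on torsion groups, where it is used under these two assumptions. We remove the first one and bring the second down to the first moment, which is optimal for convergence by Corollary \ref{cor sharp}. Our proof does not use Izeki's theorem.

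Without a moment condition the path need not converge, but its accumulation points remain confined. Write $\angle$ for the angular metric on $\bd X$. When $X$ is proper, set
\[
\rad(M)=\inf_{\eta\in\bd X}\ \sup_{\zeta\in M}\angle(\eta,\zeta),\qquad \rho=\inf_M\,\rad(M),
\]
where $M$ ranges over the non-empty $G$-invariant subsets of $\bd X$ that are closed in the visual topology.

\begin{thm}\label{thm accumulation}
Let $X$ be a complete $\cat(0)$ space which is proper or of finite telescopic dimension, with a non-elementary action of a countable group $G$. Let $\mu$ be any admissible probability measure on $G$. Then almost surely $d(x,Z_nx)\to\infty$, and there is a point $z(\omega)\in\bd X$ such that every accumulation point $\xi\in\bd X$ of $(Z_n(\omega)x)_n$ satisfies
\[
\angle(\xi,z(\omega))\leq\frac\pi2 .
\]
If $X$ is proper, then $\rho\geq\pi/2$ and the bound improves to $\angle(\xi,z(\omega))\leq\pi-\rho$.
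\end{thm}

A rank one isometry forces $\rho=\pi$, so the convergence theorem of \cite{LB22} is the extreme case of this statement (Corollary \ref{cor rank one}). In finite telescopic dimension, Bader, Duchesne and L\'ecureux \cite{BDL16} constructed equivariant maps from the Poisson boundary to $\bd X$. They asked whether such a map can be far, in the Tits metric, from the limit of the walk. Proposition \ref{prop distance} shows that it is always within $\pi/2$ of every accumulation point. The same proposition gives a form of Theorem \ref{thm accumulation} which remains meaningful when $X$ is not proper and the path has no accumulation point.

Our last result shows that neither the moment condition in Theorem \ref{thm drift} nor the constant in Theorem \ref{thm accumulation} can be improved.

\begin{thm}\label{thm divergence}
Let a countable group $G$ act cocompactly on a proper $\cat(0)$ space $X$, and let $M_1,\dots,M_r$ be non-empty closed invariant subsets of $\bd X$. Let $\psi:[0,\infty)\to[0,\infty)$ be non-decreasing, with $\psi(t)=o(t)$. Then there is a symmetric admissible measure $\mu$ with $\sum_g\mu(g)\psi(d(x,gx))<\infty$ such that, almost surely, $(Z_nx)_n$ has an accumulation point in each $M_i$.
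\end{thm}

\begin{cor}\label{cor sharp}
Let $T$ be the Cayley tree of the free group $F_2$, and let $\psi$ be as above.
\begin{enumerate}
\item For $F_2\times F_2$ acting on $T\times T$, some admissible random walk with finite $\psi$-moment almost surely fails to converge in the visual compactification.
\item For $D_\infty\times F_2$ acting on $\RR\times T$, some admissible random walk with finite $\psi$-moment almost surely accumulates at two points at angular distance $\pi$. In particular, no ball of radius less than $\pi/2$ contains its accumulation points.
\end{enumerate}
Both actions are non-elementary.
\end{cor}

The proofs rest on the convex function $f$ obtained by averaging horofunctions against a stationary measure. Adams and Ballmann \cite{AB98} used such averages for invariant measures, and the link between zero drift and harmonicity of horofunctions is at the heart of \cite{Ize23}. If the drift vanishes, then $f$ is harmonic on the whole of $X$. We show that a harmonic convex function attains its minimum (Proposition \ref{prop minimum}). The set where it does is invariant, and this produces a Euclidean factor. For Theorem \ref{thm accumulation} we study the limit of the translates $Z_n\cdot f$. Here we borrow the minimal convex sets with prescribed boundary of Leeb \cite{Lee00} and Caprace and Monod \cite{CM09}, and a variant of the $\pi$-convergence of Papasoglu and Swenson \cite{PS09}, which is also the main tool of \cite{LB22}.

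Section \ref{background} fixes the notation and collects the geometric facts that we need. Theorem \ref{thm drift} is proved in Section \ref{section drift} and Theorem \ref{thm accumulation} in Section \ref{section accumulation}. Section \ref{section optimality} contains the proof of Theorem \ref{thm divergence} and a discussion of the hypotheses.

\section{Background}\label{background}

\subsection{Random walks and general setting}

Let $(\Omega,\PP)$ be the space of sequences $\omega=(\omega_1,\omega_2,\dots)$ in $G$, with the product measure given by $\mu$. The shift $S\omega=(\omega_2,\omega_3,\dots)$ is ergodic. We fix a basepoint $x\in X$, and write $|y|=d(x,y)$ for $y\in X$ and $|g|=d(x,gx)$ for $g\in G$. If $\mu$ has finite first moment, Kingman's theorem gives $\lambda=\lim\frac1n\EE|Z_n|$. The statements of the introduction do not depend on $x$.

Our reference for $\cat(0)$ geometry is \cite{BH99}. The space $X$ has \emph{finite telescopic dimension} if the geometric dimension of its asymptotic cones is bounded. Like properness, this passes to closed convex subsets. Topological terms on $\bd X$ refer to the visual topology. The angular metric $\angle(\xi,\zeta)=\sup_p\angle_p(\xi,\zeta)$ is the minimum of $\pi$ and the Tits metric. It is invariant and lower semicontinuous, and it is preserved by the inclusion $\bd Y\subseteq\bd X$ for $Y$ closed and convex \cite[Chapter II.9]{BH99}.

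We use two more standard facts. A chain of non-empty bounded closed convex subsets of $X$ has non-empty intersection. A countably supported probability measure $m$ on $X$ with finite first moment has a barycentre $p$, and $\varphi(p)\leq\int\varphi\,dm$ for every convex Lipschitz function $\varphi$ \cite[Theorem 6.2]{Stu03}.

\subsection{Non-elementary actions}

In this subsection $X$ is proper or of finite telescopic dimension, and the action is non-elementary. Both lemmas are well known.

\begin{lem}\label{displacement}
There are a finite set $Q\subseteq G$ and $R\geq1$ such that
\[
\max_{s\in Q}\big(d(y,sy)-|s|\big)\geq|y|/R\qquad\text{whenever }|y|\geq R.
\]
\end{lem}

\begin{proof}
The left-hand side is convex in $y$ and vanishes at $x$. It is therefore enough to find $Q$ and $R$ for which it is at least $1$ on the sphere of radius $R$. If there are none, exhausting $G$ by finite sets gives points $y_k$ with $|y_k|=k$ such that $d(y_k,gy_k)$ is bounded for each $g\in G$. If $X$ is proper, any accumulation point of $(y_k)$ is fixed by $G$. In finite telescopic dimension, the existence of such a sequence (evanescence) implies that $G$ fixes a point of $X\cup\bd X$ \cite[Proposition 1.8(i)]{CL10}. Both conclusions are excluded.
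\end{proof}

An action is \emph{minimal} if there is no proper non-empty closed convex invariant subset. We call it \emph{reduced} if it is non-elementary and minimal, and if the space has no Euclidean factor.

\begin{lem}\label{reduction}
There is a closed convex invariant subset of $X$ which splits equivariantly as $\RR^k\times X'$, where $X'$ is separable and the action on $X'$ is reduced.
\end{lem}

\begin{proof}
The projection $p$ of $x$ on a non-empty closed convex invariant set satisfies $d(p,sp)\leq|s|$ for all $s$, so $|p|<R$ by Lemma \ref{displacement}. By Zorn's lemma there is a minimal such set $Y$. It is the closed convex hull of an orbit, hence separable. By \cite[Theorem II.6.15]{BH99}, $Y$ splits equivariantly as $E\times X'$, where $E$ is a Hilbert space and $X'$ has no Euclidean factor. The assumption on $X$ makes $E$ finite-dimensional.

The action on $X'$ is minimal, and it has no fixed point at infinity because $\bd X'\subseteq\bd X$. If $X'$ contained an invariant flat $F$, then $E\times F$ would be an invariant flat of $X$.
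\end{proof}

\subsection{Convex functions and the angular metric}

Here $X$ is any complete $\cat(0)$ space. Let $\mathcal C$ be the set of convex $1$-Lipschitz functions on $X$ vanishing at $x$. It is compact for pointwise convergence, and metrizable if $X$ is separable. The group acts on it by
\[
(g\cdot\varphi)(y)=\varphi(g^{-1}y)-\varphi(g^{-1}x).
\]
It contains the functions $h_p=d(p,\cdot)-|p|$ for $p\in X$, and the Busemann functions $b_\xi$ for $\xi\in\bd X$, normalised at $x$. We have $h_{p_k}\to b_\xi$ when $p_k\to\xi$. Moreover $g\cdot b_\xi=b_{g\xi}$, and in particular
\begin{equation}\label{eq inverse}
b_{g\xi}(gx)=-b_\xi(g^{-1}x).
\end{equation}

Let $c$ be the ray from $p$ to $\xi$, and let $q\in X$. Since $t\mapsto d(q,c(t))^2-t^2$ is convex, the quotient below is non-decreasing in $t>0$. Taking its limits at $0$ and at $\infty$ gives
\begin{equation}\label{eq comparison}
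-d(p,q)\cos\angle_p(q,\xi)\ \leq\ \frac{d(q,c(t))^2-d(q,p)^2-t^2}{2t}\ \leq\ b_\xi(q)-b_\xi(p).
\end{equation}

The \emph{slope} of a convex Lipschitz function $\varphi$ at $\zeta\in\bd X$ is $\varphi_\infty(\zeta)=\lim\varphi(c(t))/t$, where $c$ is any ray to $\zeta$. It is non-positive exactly when $\varphi$ is non-increasing along the rays to $\zeta$. Hence $\{\varphi_\infty\leq0\}$ is the boundary of each non-empty sublevel set of $\varphi$. By \cite[Proposition II.9.8]{BH99},
\begin{equation}\label{eq slope}
(b_\xi)_\infty(\zeta)=-\cos\angle(\xi,\zeta).
\end{equation}
If $\varphi_k\to\varphi$ in $\mathcal C$ and if $y_k\in X$ converges to $\zeta\in\bd X$, then convexity along the segments $[x,y_k]$ gives
\begin{equation}\label{eq semicontinuity}
\varphi_\infty(\zeta)\leq\liminf_k\frac{\varphi_k(y_k)}{|y_k|}.
\end{equation}

The next two lemmas are versions of \cite[Proposition 4.2]{CL10} and \cite[Proposition 3.2]{CM09}.

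\begin{lem}\label{steepest}
Let $\varphi\in\mathcal C$ satisfy $\liminf_{|y|\to\infty}\varphi(y)/|y|=-\sigma<0$. Then $\varphi_\infty$ has a unique minimiser $z(\varphi)\in\bd X$. Every sequence $(y_k)$ with $|y_k|\to\infty$ and $\varphi(y_k)/|y_k|\to-\sigma$ converges to $z(\varphi)$.
\end{lem}

\begin{proof}
Let $(y_k)$ be such a sequence, and let $c_k$ parametrise $[x,y_k]$ by arc length. Given $\varepsilon>0$, there is $A$ such that $\varphi(y)\geq-(\sigma+\varepsilon)|y|-A$ for all $y$. Fix $t>0$, and let $m$ be the midpoint of $c_k(t)$ and $c_l(t)$. As $k,l\to\infty$, convexity gives $\varphi(m)\leq-\sigma t+o(1)$, so that $|m|\geq(\sigma t-A)/(\sigma+\varepsilon)-o(1)$. On the other hand,
\[
d(c_k(t),c_l(t))^2\leq4(t^2-|m|^2).
\]
So $\limsup_{k,l}d(c_k(t),c_l(t))/t$ tends to $0$ as $t\to\infty$. This quantity is non-decreasing in $t$, hence identically zero. Thus $(y_k)$ converges to a boundary point.

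Interlacing two sequences shows that this point does not depend on $(y_k)$. Its slope is at most $-\sigma$ by \eqref{eq semicontinuity}, while $\varphi_\infty\geq-\sigma$ everywhere. Uniqueness follows by taking $(y_k)$ along a ray of slope $-\sigma$.
\end{proof}

\begin{lem}\label{nested}
Assume that $X$ is proper. Let $(C_\alpha)$ be a chain of non-empty closed convex sets with empty intersection, and put $N=\bigcap_\alpha\bd C_\alpha$. Then there is $z\in N$ such that $\angle(z,\zeta)\leq\pi/2$ for all $\zeta\in N$.
\end{lem}

\begin{proof}
The projections of $x$ on the sets $C_\alpha$ are unbounded, so a sequence $p_k\in C_{\alpha_k}$ of them converges to some $z\in\bd X$. Each $C_\alpha$ contains $C_{\alpha_k}$ for large $k$, hence $z\in N$. For $\zeta\in N$, the ray $c$ from $p_k$ to $\zeta$ lies in $C_{\alpha_k}$. Therefore $d(x,c(t))\geq d(p_k,c(t))$ for all $t$, and $b_\zeta(p_k)\leq0$. We conclude by \eqref{eq slope} and \eqref{eq semicontinuity}.
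\end{proof}

\subsection{Stationary measures and boundary maps}

Assume that $X$ is separable. A probability measure $\nu$ on a $G$-space is \emph{stationary} if $\nu=\sum_g\mu(g)\,g\nu$. Its support is then invariant, because $\mu$ is admissible. Every non-empty compact metrizable $G$-space carries a stationary measure. On such a space, for almost every $\omega$ there is a probability measure $\nu_\omega$ such that
\begin{equation}\label{eq limit measures}
Z_n(\omega)g\nu\longrightarrow\nu_\omega\quad\text{for all }g\in G,\qquad\text{and}\qquad\nu_\omega=\omega_1\nu_{S\omega};
\end{equation}
see \cite{Fur73} or \cite[Chapter 2]{BQ16}.

For a probability measure $\nu$ on $\mathcal C$, or on $\bd X$ viewed inside $\mathcal C$, put
\[
f_\nu(y)=\int\varphi(y)\,d\nu(\varphi).
\]
Then $f_\nu\in\mathcal C$ and $f_{g\nu}=g\cdot f_\nu$. If $\nu$ is stationary, the function $f=f_\nu$ satisfies
\begin{equation}\label{eq stationary}
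f(y)=\sum_g\mu(g)\big(f(g^{-1}y)-f(g^{-1}x)\big).
\end{equation}
When $\mu$ has finite first moment, or when $f$ is bounded on the orbit $Gx$, we can split this sum and iterate. We obtain
\begin{equation}\label{eq kappa}
\EE f(Z_n^{-1}y)=f(y)+n\kappa,\qquad\text{where }\kappa=\sum_g\mu(g)f(g^{-1}x).
\end{equation}
The next lemma needs no moment condition.

\begin{lem}\label{no descent}
Assume that $G$ fixes no point of $\bd X$. Let $\nu$ be a stationary measure on $\bd X$, and put $f=f_\nu$. Then $\liminf_{|y|\to\infty}f(y)/|y|\geq0$. In particular $f_\infty\geq0$. Moreover, the set $\{f_\infty=0\}$ is invariant.
\end{lem}

\begin{proof}
By \eqref{eq stationary} and dominated convergence, $f_\infty(\zeta)=\sum_g\mu(g)f_\infty(g^{-1}\zeta)$. Since $\mu$ is admissible, the set of minimisers of $f_\infty$ is invariant. If the lower limit were negative, this set would be a single point by Lemma \ref{steepest}, which is excluded. Finally, $\{f_\infty=0\}$ is either empty or equal to the set of minimisers.
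\end{proof}

\begin{Def}
A \emph{boundary map} is a measurable map $z:\Omega\to\bd X$ such that $z(\omega)=\omega_1z(S\omega)$ almost surely.
\end{Def}

The law $\nu$ of a boundary map is stationary, and $Z_n\nu$ is the conditional law of $z$ given $\omega_1,\dots,\omega_n$. The martingale convergence theorem, applied to a countable basis of $\bd X$, shows that almost surely
\begin{equation}\label{eq dirac}
Z_n(\omega)\nu(U)\longrightarrow1\quad\text{for every neighbourhood $U$ of }z(\omega).
\end{equation}
The following result is \cite[Theorem 1.1]{BDL16}. The version for boundary pairs given in that paper covers non-symmetric measures.

\begin{thm}[Bader--Duchesne--L\'ecureux]\label{BDL}
If $X$ has finite telescopic dimension and $G$ preserves no flat, there is a measurable equivariant map from the Poisson boundary of $(G,\mu)$ to $\bd X$. In other words, there is a boundary map.
\end{thm}

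\section{Positivity of the drift}\label{section drift}

Throughout this section, $X$ is proper or of finite telescopic dimension.

\subsection{Superharmonic convex functions}

\begin{prop}\label{prop minimum}
Assume that the action is non-elementary. Let $\mu_1$ be a probability measure on $G$ with full support and finite first moment. Let $f$ be a convex Lipschitz function such that
\[
\sum_g\mu_1(g)f(gy)\leq f(y)\qquad\text{for all }y\in X.
\]
Then $f$ attains its minimum, and the set of its minimisers is invariant.
\end{prop}

\begin{proof}
Take $Q$ and $R$ as in Lemma \ref{displacement}, and put
\[
A=\max_{s\in Q}|s|,\qquad\alpha=\min_{s\in Q\cup\{e\}}\mu_1(s)>0,\qquad\beta=\Big(1-\frac1{4R^2}\Big)^{1/2}<1.
\]
Let $a>\inf f$, let $y$ be the projection of $x$ on $\{f\leq a\}$, and set $r=|y|$. We bound $r$ independently of $a$.

Suppose that $r\geq R$. Choose $s\in Q$ with $d(y,sy)\geq r/R$, and let $m$ be the midpoint of $y$ and $sy$. We have $r-A\leq|sy|\leq r+A$, so the $\cat(0)$ inequality gives
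\[
|m|^2\leq(r+A)^2-\frac{r^2}{4R^2}\leq\Big(\beta r+\frac A\beta\Big)^2.
\]
Let $p$ be the barycentre of the probability measure
\[
\sum_g\mu_1(g)\delta_{gy}-\alpha\delta_y-\alpha\delta_{sy}+2\alpha\delta_m .
\]
Since $2f(m)\leq f(y)+f(sy)$, we get $f(p)\leq\sum_g\mu_1(g)f(gy)\leq a$. By the choice of $y$, it follows that $|p|\geq r$. The barycentre inequality for the convex function $|\cdot|$ now gives
\[
r\leq|p|\leq r+\sum_g\mu_1(g)|g|-\alpha(2r-A)+2\alpha\Big(\beta r+\frac A\beta\Big).
\]
Hence $2\alpha(1-\beta)r$ is bounded by a constant that does not depend on $a$.

Thus all the sets $\{f\leq a\}$ with $a>\inf f$ meet one fixed closed ball. Their intersection is therefore non-empty, and $f$ has a minimum. If $y$ is a minimiser, the hypothesis forces $f(gy)=f(y)$ for every $g\in G$.
\end{proof}

\subsection{Averages of horofunctions}

If $X$ is proper, put $K=\bd X$. Otherwise, let $K$ be the closure of $\{h_p:p\in X\}$ in $\mathcal C$. When the action is reduced, $X$ is separable and unbounded, so $K$ is a non-empty compact metrizable $G$-space.

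\begin{prop}\label{non constant}
If the action is reduced, then $f_\nu$ is non-constant for every probability measure $\nu$ on $K$.
\end{prop}

\begin{proof}
Suppose that $f_\nu=0$. If $m$ is the midpoint of $p$ and $q$, the function $\varphi\mapsto\varphi(p)+\varphi(q)-2\varphi(m)$ is continuous and non-negative on $K$, and its integral is zero. So every element of $F=\supp\nu$ is affine along geodesics.

Assume first that $X$ is not proper. We apply \cite[Proposition 4.8]{CL10}: a space of finite telescopic dimension which is not a point, on which the isometry group acts minimally, and for which the closure of $\{h_p\}$ contains an affine function, splits off a line. This is a contradiction.

Assume now that $X$ is proper. The following argument is in the spirit of \cite{AB98}. For $\xi\in F$ and $t\geq0$, let $\Phi_\xi^t(p)$ be the point at distance $t$ from $p$ on the ray $[p,\xi)$. The map $\Phi_\xi^t$ is $1$-Lipschitz. We have $b_\xi-b_\xi(p)\leq d(\cdot,\Phi^1_\xi p)-1$, with equality at $p$. By the first variation formula, the derivative of $b_\xi$ at $p$ along $[p,q]$ is therefore at most $-\cos\angle_p(q,\xi)$. As $b_\xi$ is affine, both inequalities in \eqref{eq comparison} are equalities:
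\begin{equation}\label{eq flat}
d(q,\Phi_\xi^tp)^2=d(q,p)^2+t^2+2t\big(b_\xi(q)-b_\xi(p)\big).
\end{equation}

For $\xi,\zeta\in F$, write $\langle\xi,\zeta\rangle=\cos\angle(\xi,\zeta)$. By \eqref{eq slope}, the affine function $b_\xi$ decreases at the constant rate $\langle\xi,\zeta\rangle$ along every ray to $\zeta$. In particular $\langle\xi,\zeta\rangle=-b_\xi(\Phi^1_\zeta x)$ is continuous on $F\times F$. For a finite measure $m$ on $F$, put $I(m)=\iint\langle\xi,\zeta\rangle\,dm(\xi)\,dm(\zeta)$. Then
\[
I(\nu)=-\int f_\nu(\Phi^1_\zeta x)\,d\nu(\zeta)=0.
\]
If $m=\sum_it_i\delta_{\xi_i}$ is a finite sum, let $\tau_m$ be the composition of the maps $\Phi_{\xi_i}^{t_i}$, in any order. Induction on the number of terms, using \eqref{eq flat}, gives $d(p,\tau_mp)^2=I(m)$ for all $p\in X$.

Choose a non-empty open set $U\subseteq F$ such that $\langle\cdot,\cdot\rangle>0$ on $U\times U$. Approximate $\nu|_U$ and $\nu|_{F\setminus U}$ weakly by finitely supported measures $m_k$ and $m_k'$ on $F$. By the Ascoli theorem, we may assume that $\tau_{m_k}$ and $\tau_{m'_k}$ converge to $1$-Lipschitz maps $\tau$ and $\tau'$. For all $p\in X$,
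\[
d(p,\tau p)^2=I(\nu|_U)>0,\qquad d(p,\tau\tau'p)^2=d(p,\tau'\tau p)^2=I(\nu)=0.
\]
So $\tau$ is an isometry with constant non-zero displacement. By \cite[Theorem II.6.15]{BH99}, $X$ has a Euclidean factor, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm drift}}

\begin{proof}[Proof of Theorem \ref{thm drift}]
(i) $\Rightarrow$ (ii). Take the basepoint in the subspace $\RR^k\times X'$ of Lemma \ref{reduction}. The projection to $X'$ is equivariant and $1$-Lipschitz, so it increases neither the first moment nor the drift. We may thus assume that the action is reduced.

Let $\nu$ be a stationary measure on $K$, and put $f=f_\nu$. By \eqref{eq kappa},
\[
n|\kappa|=\big|\EE f(Z_n^{-1}x)\big|\leq\EE|Z_n|,
\]
so $|\kappa|\leq\lambda$. Suppose that $\lambda=0$. Let $\mu_1$ be the average of the laws of $Z_n^{-1}$, for $n\geq1$, with weights $2^{-n}$. This measure has full support and finite first moment, and \eqref{eq kappa} gives $\sum_g\mu_1(g)f(gy)=f(y)$ for all $y$. By Proposition \ref{prop minimum}, the minimisers of $f$ form a non-empty closed convex invariant set. By minimality $f$ is constant, which contradicts Proposition \ref{non constant}.

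(ii) $\Rightarrow$ (iii). By \cite[Theorem 2.1]{KM99}, there is almost surely a geodesic ray $\gamma$ with $d(\gamma(\lambda n),Z_nx)=o(n)$. Then $Z_nx\to\gamma(\infty)$.

(iii) $\Rightarrow$ (i). Suppose that $F$ is an invariant flat, and take $x\in F$. The limit of $(Z_nx)_n$ is a boundary map with values in the round sphere $\bd F$, on which $G$ acts by isometries. Let $\nu$ be its law. The integral $\iint\angle(\xi,\zeta)\,d\nu(\xi)\,d\nu(\zeta)$ is unchanged when $\nu$ is replaced by $Z_n\nu$, so it vanishes by \eqref{eq dirac}. Hence $\nu$ is a Dirac mass. Its support is then a fixed point at infinity, which is excluded.
\end{proof}

\section{Accumulation points of the random walk}\label{section accumulation}

From now on, no moment condition is imposed on $\mu$.

\subsection{Distance to a boundary map}

\begin{prop}\label{prop distance}
Let $X$ be a separable complete $\cat(0)$ space, and assume that $G$ fixes no point of $\bd X$. Let $z$ be a boundary map, with law $\nu$. Put $\theta=\pi/2$ or, if $X$ is proper, $\theta=\pi-\rad(\supp\nu)$. Then almost surely $|Z_n|\to\infty$, and
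\begin{equation}\label{eq limsup}
\limsup_n\big(d(y,Z_nx)-d(x,Z_nx)\big)\leq-|y|\cos\theta\qquad\text{for all }y\in[x,z(\omega)).
\end{equation}
In particular, every accumulation point $\xi\in\bd X$ of the path satisfies $\angle(\xi,z(\omega))\leq\theta$.
\end{prop}

\begin{proof}
Fix $\omega$ satisfying \eqref{eq dirac}, and write $z=z(\omega)$. By the Borel--Cantelli lemma, every subsequence of $(Z_n)$ has a further subsequence $(g_k)$ such that
\begin{equation}\label{eq ae}
g_k\zeta\to z\qquad\text{for $\nu$-almost every }\zeta.
\end{equation}

Suppose that such a subsequence satisfies $|g_k|\leq A$ for all $k$. The measure $\nu$ is not a Dirac mass, so \eqref{eq ae} holds for two distinct points $\zeta$ and $\zeta'$. For some $t$, the rays from $x$ to $\zeta$ and $\zeta'$ are at distance at least $2A+1$ at time $t$. The rays from $x$ to $g_k\zeta$ and $g_k\zeta'$ are then at distance at least $1$ at time $t$. This is absurd, since both converge to the ray $[x,z)$. Hence $|Z_n|\to\infty$.

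Let $y\in[x,z)$ with $t=|y|>0$, and put $a=\limsup_nh_{Z_nx}(y)/t$. Choose $(g_k)$ realising this upper limit and satisfying \eqref{eq ae}. Let $\zeta$ be such that $g_k\zeta\to z$, and let $y_k$ be the point at distance $t$ from $x$ on the ray $[x,g_k\zeta)$. Then $y_k\to y$, so $d(g_kx,y_k)=|g_k|+ta+o(1)$. By \eqref{eq comparison},
\[
b_{g_k\zeta}(g_kx)\geq\frac{d(g_kx,y_k)^2-|g_k|^2-t^2}{2t}=(a+o(1))\,|g_k|.
\]
Using \eqref{eq inverse}, we obtain
\begin{equation}\label{eq dual}
\limsup_k\frac{b_\zeta(g_k^{-1}x)}{|g_k|}\leq-a\qquad\text{for $\nu$-almost every }\zeta.
\end{equation}
These quotients lie in $[-1,1]$, so Fatou's lemma gives $\limsup_kf_\nu(g_k^{-1}x)/|g_k|\leq-a$. By Lemma \ref{no descent}, $a\leq0$. This is \eqref{eq limsup} for $\theta=\pi/2$.

If $X$ is proper, we may also assume that $g_k^{-1}x\to\eta\in\bd X$. Then \eqref{eq dual}, \eqref{eq slope} and \eqref{eq semicontinuity} give $\cos\angle(\zeta,\eta)\geq a$ for $\nu$-almost every $\zeta$. By lower semicontinuity of $\angle$, this holds for all $\zeta\in\supp\nu$. Therefore $a\leq\cos\rad(\supp\nu)$, which is \eqref{eq limsup} for $\theta=\pi-\rad(\supp\nu)$.

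Finally, if a subsequence of $(Z_nx)$ converges to $\xi$, then \eqref{eq limsup} gives $b_\xi(y)\leq-|y|\cos\theta$ on $[x,z)$. By \eqref{eq slope}, $\angle(\xi,z)\leq\theta$.
\end{proof}

\subsection{Construction of a boundary map}

Theorem \ref{BDL} does not apply to general proper spaces, whose Tits boundary may have infinite dimension. We treat these spaces by a dichotomy.

\begin{Def}
A subset of $\bd X$ is \emph{small} if it is non-empty, closed and invariant, and if its angular diameter is at most $\pi/2$.
\end{Def}

\begin{prop}\label{prop boundary map}
Assume that $X$ is proper, that the action is reduced, and that $\bd X$ has no small subset. Then there is a boundary map.
\end{prop}

\begin{proof}
Let $\nu$ be a stationary measure on $\bd X$, and put $f=f_\nu$. By Lemma \ref{no descent}, the set $N=\{f_\infty=0\}$, which may be empty, is invariant. It is the boundary of every non-empty sublevel set of $f$, and in particular it is closed.

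\medskip\noindent\textbf{Step 1: a minimal convex set.}
Let $\mathcal F$ be the family of non-empty closed convex sets with boundary $N$. It is $G$-invariant. Every chain in $\mathcal F$ has non-empty intersection. Indeed, Lemma \ref{nested} would otherwise show that
\[
\{z\in N:\angle(z,\zeta)\leq\pi/2\text{ for all }\zeta\in N\}
\]
is non-empty, and this set would be small. The intersection of the chain contains the rays from any of its points to $N$, so it belongs to $\mathcal F$.

It follows that $f$ attains its minimum. By Zorn's lemma, the set of minimisers contains a minimal element $C$ of $\mathcal F$. A change of basepoint modifies $f$ by a constant, so we may assume that $x\in C$. Then $f\geq0$ on $X$ and $f=0$ on $C$.

Let $\varphi$ be a convex Lipschitz function with $\varphi_\infty\leq0$ on $N$, and let $g\in G$. For $p\in gC$, the set $gC\cap\{\varphi\leq\varphi(p)\}$ belongs to $\mathcal F$, so it equals $gC$. Hence $\varphi$ is constant on $gC$. This applies to $f$, and to $d(\cdot,hC)$ for each $h\in G$. Consequently, the function $\ell(g)=d(C,gC)$ satisfies
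\[
\ell(g^{-1})=\ell(g),\qquad\ell(gh)\leq\ell(g)+\ell(h),\qquad0\leq f(gx)\leq\ell(g).
\]

\medskip\noindent\textbf{Step 2: there are $\varepsilon,A>0$ such that $f(gx)\geq\varepsilon\ell(g)-A$ for all $g$.}
Otherwise, there are elements $g_k$ with $f(g_kx)<\ell(g_k)/k-k$, and in particular $\ell(g_k)\to\infty$. Let $y_k$ be the projection of $x$ on $g_kC$. By Step 1,
\[
|y_k|=\ell(g_k)=d(y_k,C)\qquad\text{and}\qquad f(y_k)=f(g_kx).
\]
Pass to a subsequence so that $y_k\to\eta\in\bd X$. By \eqref{eq semicontinuity}, $f_\infty(\eta)\leq0$. Thus $\eta\in N$, and the ray $[x,\eta)$ lies in $C$. But $d(\cdot,C)$ grows at unit speed along each segment $[x,y_k]$, hence along $[x,\eta)$. This is a contradiction.

\medskip\noindent\textbf{Step 3: almost surely, $\ell(Z_n)$ is unbounded.}
Suppose first that $\ell$ is bounded on $G$. Then $f$ is bounded on $Gx$, so \eqref{eq kappa} holds and forces $\kappa=0$. Since $f\geq0$ and $\mu$ is admissible, $f$ vanishes on $Gx$. It then vanishes on the closed convex hull of $Gx$, which is $X$. This contradicts Proposition \ref{non constant}.

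So for each integer $j$ there is $g\in G$ with $\ell(g)>2j$. Write $g$ as a product of $m$ elements of $\supp\mu$. Almost surely this word occurs among the increments, so that $Z_{n+m}=Z_ng$ for some $n$. One of $\ell(Z_n)$ and $\ell(Z_{n+m})$ is then larger than $j$.

\medskip\noindent\textbf{Step 4: conclusion.}
By \eqref{eq limit measures}, $Z_n\cdot f$ converges almost surely to $f_\omega:=f_{\nu_\omega}$, and $f_\omega=\omega_1\cdot f_{S\omega}$. Choose a subsequence $(g_k)$ of $(Z_n)$ with $\ell(g_k)\to\infty$, and let $y_k$ be the projection of $x$ on $g_kC$. Then $|y_k|=\ell(g_k)$ and $f(g_k^{-1}y_k)=0$. By Step 2,
\[
(g_k\cdot f)(y_k)=-f(g_k^{-1}x)\leq-\varepsilon|y_k|+A.
\]
By \eqref{eq semicontinuity}, the slope of $f_\omega$ at any accumulation point of $(y_k)$ is at most $-\varepsilon$. So Lemma \ref{steepest} applies, and we set $z(\omega)=z(f_\omega)$.

The uniqueness in that lemma gives $z(\omega)=\omega_1z(S\omega)$. It remains to check measurability. The function $f_\omega$ has no minimum, so its minimisers on the closed ball of radius $k$ about $x$ lie on the sphere. By strict convexity of balls there is only one, and it depends continuously on $f_\omega$. By Lemma \ref{steepest}, these points converge to $z(\omega)$ as $k\to\infty$.
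\end{proof}

\subsection{Small invariant sets}

\begin{prop}\label{prop small}
Assume that $X$ is proper, that the action is non-elementary, and that $\bd X$ has a small subset $N$. Then almost surely $|Z_n|\to\infty$, and the accumulation points of $(Z_nx)_n$ lie in a closed angular ball of radius $\pi/2$.
\end{prop}

\begin{proof}
We first observe that $f_m$ has no minimum, for any probability measure $m$ on $N$. Indeed, let $y\in X$ and $\zeta\in\supp m$, and let $y'$ be the point at distance $1$ from $y$ on the ray $[y,\zeta)$. By \eqref{eq slope}, $b_\xi(y')\leq b_\xi(y)$ for all $\xi\in N$. The inequality is strict for $\xi$ near $\zeta$, so $f_m(y')<f_m(y)$.

Let $\nu$ be a stationary measure on $N$, put $f=f_\nu$, and fix $\omega$ satisfying \eqref{eq limit measures}. Suppose that $(Z_nx)$ has a bounded subsequence. By the Ascoli theorem, a subsequence of $(Z_n)$ converges to an isometry $\gamma$ of $X$. Then $\gamma g\nu=\nu_\omega$ for all $g\in G$, so $\nu$ is invariant. It follows that
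\[
f(gy)=f(y)+f(gx)\qquad\text{and}\qquad f(g^{-1}x)=-f(gx).
\]
Any symmetric measure $\mu_1$ with full support and finite first moment therefore satisfies $\sum_g\mu_1(g)f(gy)=f(y)$. By Proposition \ref{prop minimum}, $f$ has a minimum, contrary to our observation. Hence $|Z_n|\to\infty$.

The functions $Z_n\cdot f$ converge to $f_\omega=f_{\nu_\omega}$, and Lemma \ref{no descent} gives
\[
(Z_n\cdot f)(Z_nx)=-f(Z_n^{-1}x)\leq o(|Z_n|).
\]
By \eqref{eq semicontinuity}, $f_\omega$ has non-positive slope at every accumulation point of the path. These points thus lie in the boundary of every non-empty sublevel set of $f_\omega$. Since $f_\omega$ has no minimum, these sublevel sets form a chain with empty intersection, and Lemma \ref{nested} concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm accumulation}}

\begin{proof}[Proof of Theorem \ref{thm accumulation}]
If $X$ has finite telescopic dimension, replace it by the closed convex hull of $Gx$, which is separable. Theorem \ref{BDL} provides a boundary map, and Proposition \ref{prop distance} gives the bound $\pi/2$.

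Assume that $X$ is proper. Suppose that a non-empty closed invariant set $M$ lies in an angular ball of radius less than $\pi/2$, with centre $\eta$. Let $\nu$ be a stationary measure on $M$. By \eqref{eq slope}, $(f_\nu)_\infty(\eta)<0$, which contradicts Lemma \ref{no descent}. Hence $\rho\geq\pi/2$.

If $\bd X$ has a small subset, then $\rho=\pi/2$ and Proposition \ref{prop small} gives the result. Otherwise, let $X'$ be given by Lemma \ref{reduction}. Its boundary has no small subset either, so Proposition \ref{prop boundary map} yields a boundary map with values in $\bd X'\subseteq\bd X$. The support of its law is closed and invariant, hence has radius at least $\rho$. We conclude by applying Proposition \ref{prop distance} in $X$.
\end{proof}

\begin{cor}\label{cor rank one}
Let $X$ be proper, and let the action be non-elementary with $\rho=\pi$. Then every admissible random walk converges almost surely to a point of $\bd X$. These assumptions hold if $G$ contains a rank one isometry, fixes no point of $\bd X$ and preserves no geodesic line.
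\end{cor}

\begin{proof}
If $\rho=\pi$, Theorem \ref{thm accumulation} shows that the path has a single accumulation point in the compact space $X\cup\bd X$, and that this point lies in $\bd X$.

Let $g\in G$ be a rank one isometry. It fixes no point of $X$. It also preserves no flat of dimension at least $2$, since it would have an axis in that flat. So the action is non-elementary. The isometry $g$ acts on $\bd X$ with north-south dynamics, and each of its fixed points $g^\pm$ is at angle $\pi$ from every other boundary point; see \cite[Section III.3]{Bal95} and \cite[Section 2]{LB22}. A non-empty closed invariant set $M$ has at least two points, so it contains both $g^+$ and $g^-$. Hence $\rad(M)=\pi$.
\end{proof}

\section{Optimality}\label{section optimality}

\subsection{Divergent random walks}

The idea is to add to a fixed measure rare and very long jumps towards the sets $M_i$.

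\begin{proof}[Proof of Theorem \ref{thm divergence}]
Choose $D$ such that every point of $X$ is within $D$ of $Gx$. Let $\mu_0$ be a symmetric probability measure on $G$ with full support and finite first moment. For each $i$, fix a ray $c_i$ from $x$ to a point of $M_i$. Let $i(k)\in\{1,\dots,r\}$ be congruent to $k$ modulo $r$.

We define $L_k$, $p_k$ and $g_k$ inductively for $k\geq1$, starting from $p_0=1/4$. Put
\[
m_k=\sum_g\mu_0(g)|g|+2\sum_{1\leq j<k}p_j|g_j|>0.
\]
Since $\psi(t)=o(t)$, we can take $L_k\geq k$ so large that $p_k:=k^2m_k/L_k$ satisfies
\[
p_k\leq p_{k-1}/2\qquad\text{and}\qquad p_k\,\psi(L_k+D)\leq2^{-k}.
\]
Then choose $g_k\in G$ with $d(g_kx,c_{i(k)}(L_k))\leq D$. The measure
\[
\mu=\Big(1-2\sum_{k\geq1}p_k\Big)\mu_0+\sum_{k\geq1}p_k\big(\delta_{g_k}+\delta_{g_k^{-1}}\big)
\]
is symmetric and admissible, and it has finite $\psi$-moment.

We sample each increment by first choosing a term of this sum, the term $\mu_0$ having index $0$. Let $\tau_k$ be the first time at which a term of index at least $k$ is chosen. At each step this happens with probability $q_k=2\sum_{j\geq k}p_j\in[2p_k,4p_k]$. Therefore
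\[
\PP(\omega_{\tau_k}=g_k)\geq\frac14\qquad\text{and}\qquad\EE|Z_{\tau_k-1}|\leq\EE\sum_{n<\tau_k}|\omega_n|\leq\frac{m_k}{q_k}\leq\frac{L_k}{k^2}.
\]
By Markov's inequality, the event
\[
E_k=\big\{\omega_{\tau_k}=g_k\ \text{ and }\ |Z_{\tau_k-1}|\leq L_k/k\big\}
\]
has probability at least $1/4-1/k$.

Suppose that $E_k$ occurs, and write $h=Z_{\tau_k-1}$ and $i=i(k)$. Let $c$ be the ray from $x$ to $hc_i(\infty)$, which is a point of $M_i$. The rays $c$ and $hc_i$ are asymptotic, so they stay within $|h|$ of each other. Hence
\[
d(Z_{\tau_k}x,c(L_k))\leq D+L_k/k=o(L_k).
\]
Fix $i$. With probability at least $1/4$, the event $E_k$ occurs for infinitely many $k$ with $i(k)=i$. Since $M_i$ is compact, the last estimate shows that the path then has an accumulation point in $M_i$. As $M_i$ is $G$-invariant, the existence of such an accumulation point is an $S$-invariant event. It therefore has probability $1$.
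\end{proof}

\begin{proof}[Proof of Corollary \ref{cor sharp}]
Both actions are cocompact and have no fixed point at infinity. They preserve no flat, since neither space lies within bounded distance of a flat.

For $T\times T$, apply Theorem \ref{thm divergence} to the boundaries of the two factors, which are disjoint.

For $\RR\times T$, apply it to the set $M$ formed by the two ends of $\RR$. The number of accumulation points of the path in $M$ is $S$-invariant, so it is almost surely equal to $1$ or almost surely equal to $2$. In the first case we would obtain a boundary map with values in $M$. Its law would be stationary, hence uniform because $G$ is transitive on $M$. This contradicts \eqref{eq dirac}. So both ends of $\RR$ are accumulation points.
\end{proof}

\subsection{Concluding remarks}

\begin{rem}
The other hypotheses of Theorem \ref{thm drift} are needed as well. A parabolic isometry of the hyperbolic plane generates a copy of $\mathbb Z$ which preserves no flat but fixes a point at infinity. The simple random walk on this group has zero drift and does not converge.

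For the assumption on $X$, let $G=\bigoplus_{\mathbb N}\mathbb Z/2\mathbb Z$ act on the cube $\{u\in\ell^2(\mathbb N):0\leq u_i\leq1\}$ by the reflections $u_i\mapsto1-u_i$. This complete $\cat(0)$ space contains no ray, and the orbits are unbounded. The action is thus non-elementary, although the boundary is empty.
\end{rem}

\begin{rem}
For a non-elementary cocompact action on a proper space, every admissible random walk converges if $\rho=\pi$, and some admissible walk diverges if $\bd X$ contains two disjoint non-empty closed invariant sets. We do not know whether one of these two cases always occurs, nor whether $\rho=\pi$ implies the existence of a rank one isometry. We also leave open whether $\liminf\frac1nd(x,Z_nx)$ is positive, in the generality of Theorem \ref{thm accumulation}, when the first moment is infinite.
\end{rem}

\end{document}
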